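\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\theoremstyle{plain}
\newtheorem*{introreversal}{Theorem~\ref{Thm:Reversal}}
\newtheorem*{introgrowth}{Theorem~\ref{Thm:Growth}}
\newtheorem*{introtowers}{Corollary~\ref{Cor:Towers}}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calG}{\mathcal{G}}

\title[Reversing orbits]{From one pseudo-Anosov flow \\ to exponentially many}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We reverse a pseudo-Anosov flow without perfect fits along a sparse link of closed orbits, obtaining a new pseudo-Anosov flow on the same hyperbolic three-manifold.
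No hypothesis on homology is needed.
We deduce that, once one such flow exists, the number of flows grows at least exponentially with the volume in every tower of covers whose injectivity radii tend to infinity.
\end{abstract}

\maketitle

\section{Introduction}

Mosher~\cite{Mosher96} describes pseudo-Anosov flows by dynamic pairs of branched surfaces.
Agol~\cite{Agol11} describes pseudo-Anosov mapping tori by veering triangulations; with Gu\'eritaud he extended this to all pseudo-Anosov flows without perfect fits (see~\cite{LMT23}).
Schleimer and Segerman~\cite{SS23} pass from a veering triangulation to a dynamic pair, as part of a dictionary between triangulations and flows.

One purpose of such a dictionary is to understand the set of \emph{all} flows on a given manifold.
This set is now known to be finite.
Barthelm\'e, Tsang, and Zung~\cite{BTZ26} prove this for flows without perfect fits, and Gabai and Li~\cite{GabaiLi26} for all pseudo-Anosov flows on closed hyperbolic manifolds.
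So pseudo-Anosov flows are rigid.
Our main result is that they are nonetheless flexible at large scales: closed orbits that are far apart may be given any directions we please.

Suppose that $L$ is a link in a hyperbolic three-manifold.
We say that $L$ is \emph{$R$--sparse} if distinct components of its preimage in $\HH^3$ are at distance at least $R$.

\begin{introreversal}
Suppose that $\Phi$ is a pseudo-Anosov flow, without perfect fits, on a closed hyperbolic three-manifold $N$.
There is a finite union $\Sigma$ of closed orbits so that, for every compact invariant set $K \subset N - \Sigma$, there is a constant $R$ as follows.
Suppose that $M$ is a finite cover of $N$ and that $L \subset M$ is an $R$--sparse link of closed orbits lying over $K$.
Orient $L$ arbitrarily.
Then $M$ carries a pseudo-Anosov flow, without perfect fits, having every oriented component of $L$ as a closed orbit, up to free homotopy.
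\end{introreversal}

When $\Phi$ is a suspension, $\Sigma$ is the union of the singular orbits.
We call two flows \emph{equivalent} if a homeomorphism homotopic to the identity takes the oriented orbits of one to those of the other.

\begin{introgrowth}
Suppose that the closed hyperbolic three-manifold $N$ carries a pseudo-Anosov flow without perfect fits.
Suppose that $M$ is a finite cover of $N$ with sufficiently large injectivity radius.
Then every degree $d$ cover of $M$ carries at least $(4/3)^d$ pairwise inequivalent pseudo-Anosov flows without perfect fits.
\end{introgrowth}

Here is a consequence.

\begin{introtowers}
Every closed hyperbolic three-manifold has a finite cover $M$ satisfying the conclusion of Theorem~\ref{Thm:Growth}.
If $N$ is as in that theorem then, in every tower of covers of $N$ with injectivity radii tending to infinity, the number of flows grows at least exponentially with the volume.
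\end{introtowers}

Each of these flows has a veering triangulation, and so a dynamic pair, on the complement of its singular orbits.
The growth is not explained by the Thurston norm.
In Corollary~\ref{Cor:Cyclic} we find surface bundles of fixed genus that carry exponentially many flows but boundedly many suspension flows.

\begin{remark}
There are two difficulties.
First, the classical way to turn a closed orbit around is to cross a wall of a fibred cone.
This needs a cohomology class that changes sign on the orbit, and our manifolds may have no cohomology at all.
We use quasimorphisms instead.
Second, the flow obtained by reversing time in a tube need not be pseudo-Anosov, so it must be tightened.
We must then show that the reversed orbit survives the tightening.
\end{remark}

In Section~\ref{Sec:Heights} we collect the facts we need about flows and quasimorphisms.
In Sections~\ref{Sec:Tubes} and~\ref{Sec:Reversal} we build the reversed flow and show that a quasimorphism increases along it.
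A separating curve in the sphere at infinity then forces the reversed orbits to survive.
In Section~\ref{Sec:Sparse} we use the Lov\'asz local lemma to find a sparse branching family of orbits in \emph{every} cover of large injectivity radius.
We count flows in Section~\ref{Sec:Counting}.

\subsection{Other work}

B\'eguin, Bonatti, and Yu~\cite{BBY17} build manifolds carrying arbitrarily many Anosov flows; Bowden and Mann~\cite{BowdenMann22} give hyperbolic examples.
Dunfield and Ramakrishnan~\cite{DR10} and Agol~\cite{Agol08} find covers with arbitrarily many fibred faces, and thus arbitrarily many suspension flows.
Parlak~\cite{Parlak} uses mutation to represent a single face by distinct flows.
In these works the manifolds, or the covers, are chosen to suit the construction.
In Corollary~\ref{Cor:Towers} the tower is arbitrary.

The two ways of foliating a sutured solid torus, which underlie our local model, go back to Gabai~\cite{Gabai83}.
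Our quasimorphisms are those of Barge and Ghys~\cite{BargeGhys88}, used in the manner of Brooks~\cite{Brooks81}.
The tightening step is a theorem of Calegari and Loukidou~\cite{CL24, CL26}.
It is closely related to the theorem of Frankel and Landry~\cite{FrankelLandry} that quasigeodesic flows can be made pseudo-Anosov.

\subsection{Future work}

We do not settle the problem of existence: our method needs one flow to start from.
Also, the growth rate per unit volume that we obtain depends on the tower.
See Section~\ref{Sec:Questions}.

\section{Flows and heights}
\label{Sec:Heights}

\subsection{Flows}

All three-manifolds are closed, connected, orientable, and hyperbolic, unless they are described as complements.
We write $\HH = \HH^3$ and fix a basepoint $z_0 \in \HH$.
Flows are continuous, and we use the same name for a flow and for its lifts.
For background on pseudo-Anosov flows and perfect fits we refer to~\cite{Fenley12}.
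Recall that the orbit space of a pseudo-Anosov flow is a plane in which a stable and an unstable leaf meet at most once.

A flow $\Phi$ on $M$ is \emph{quasigeodesic} if there are $c, C > 0$ so that $d(p, \Phi^s p) \geq cs - C$ for all $p \in \HH$ and $s \geq 0$.
Then every orbit $\gamma$ in $\HH$ is within a fixed Hausdorff distance of an oriented geodesic $\gamma^*$.
Its \emph{forward} and \emph{backward endpoints} $\gamma^+, \gamma^- \in \partial \HH$ vary continuously with $\gamma$.
The unit tangent vectors to the geodesics $\gamma^*$ give a compact set $\calG(\Phi) \subset T^1 M$.

\begin{theorem}[Fenley~\cite{Fenley12}]
\label{Thm:Fenley}
Suppose that $\Phi$ is a pseudo-Anosov flow on $M$ without perfect fits.
Then $\Phi$ is quasigeodesic.
Two orbits have the same forward (backward) endpoint exactly when they lie in the same weak stable (unstable) leaf.
No forward endpoint is a backward endpoint. \qed
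\end{theorem}

In particular, an orbit of such a flow is determined by its unordered pair of endpoints.

\subsection{Heights}

Suppose that $M = \Lambda \backslash \HH$.

\begin{definition}
A \emph{height} on $M$, with \emph{defect} $D$, is a $\Lambda$--invariant function $h \colon \HH \times \HH \to \RR$ so that
\begin{itemize}
\item $|h(p,q)| \leq D$ whenever $d(p,q) \leq 1$, and
\item $|h(p,q) + h(q,r) - h(p,r)| \leq D$ for all $p$, $q$, and $r$.
\end{itemize}
We say that $h$ \emph{climbs} along a flow $\Phi$ if there are $c, C > 0$ so that $h(p, \Phi^s p) \geq cs - C$ for all $p \in \HH$ and $s \geq 0$.
\end{definition}

Note that $|h(p,q)| \leq 2D(d(p,q) + 1)$.
So moving $p$ and $q$ a bounded distance changes $h(p,q)$ by a bounded amount.
If $h$ climbs along $\Phi$ then $\Phi$ is quasigeodesic.
Furthermore $h(z_0, \cdot)$ tends to $+\infty$ along geodesic rays to forward endpoints, and to $-\infty$ along geodesic rays to backward endpoints.

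Suppose that $F \colon T^1 M \to \RR$ is Lipschitz and \emph{odd}: that is, $F(-v) = -F(v)$.
Let $h_F(p,q)$ be the integral of $F$ along the geodesic segment $[p,q]$.
The sides of a geodesic triangle converge exponentially to each other in pairs.
Thus $h_F$ is a height, with defect bounded in terms of the supremum and the Lipschitz constant of $F$~\cite{BargeGhys88}.

The following is known; see the work of Calegari and Zung as discussed in~\cite[Section~6]{CL26}.

\begin{lemma}
\label{Lem:BaseHeight}
Suppose that $\Phi$ is a pseudo-Anosov flow without perfect fits.
Then some height climbs along $\Phi$.
\end{lemma}

\begin{proof}
By Theorem~\ref{Thm:Fenley} the compact sets $\calG(\Phi)$ and $-\calG(\Phi)$ are disjoint.
Let $f$ be the distance to the latter.
Then $F(v) = f(v) - f(-v)$ is positive on $\calG(\Phi)$, so $h_F$ climbs.
\end{proof}

A height $h$ gives a quasimorphism $g \mapsto h(z_0, g z_0)$ on $\Lambda$.
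Following~\cite{CL24}, this is \emph{uniform} if it is unbounded and if the preimage of every sufficiently large interval $[-C, C]$ is coarsely connected.
The next result combines~\cite[Theorem~4.10]{CL24} with~\cite[Theorems~6.19, 6.24, and~6.26]{CL26}; there the quasimorphism is said to be \emph{adapted} to the flow.

\begin{theorem}[Calegari--Loukidou]
\label{Thm:Tighten}
Suppose that $h$ is a height on $M$ whose quasimorphism is uniform.
Then there is a pseudo-Anosov flow $\Psi$ on $M$, without perfect fits, so that $h(z_0, \cdot)$ tends to $+\infty$ along every forward orbit of $\Psi$. \qed
\end{theorem}

\begin{lemma}
\label{Lem:Uniform}
Suppose that $h$ climbs along some flow $\Theta$ on $M$.
Then its quasimorphism is uniform.
\end{lemma}

\begin{proof}
Set $u = h(z_0, \cdot)$.
Along each orbit $u$ runs from $-\infty$ to $+\infty$, with bounded change in unit time.
So $u$ is unbounded and, for all large $C$, every orbit meets $Z = \{|u| \leq C\}$.

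Join two points of $Z$ by a path.
For each point $p$ of the path choose a time $s_p$ with $\Theta^{s_p} p \in Z$; at the endpoints choose zero.
Choose a neighbourhood $O_p$ of $p$ whose image under $\Theta^{s_p}$ has diameter at most one.
Suppose that $r \in O_p \cap O_q$.
Then $|u| \leq C + 2D$ at both $\Theta^{s_p} r$ and $\Theta^{s_q} r$.
As $h$ climbs, $|s_p - s_q|$ is bounded independently of the path.
Thus so is the distance between $\Theta^{s_p} p$ and $\Theta^{s_q} q$.
Finitely many of the $O_p$ cover the path, so $Z$ is coarsely connected.

Finally, for large $C'$ the set $\{g z_0 : |u(g z_0)| \leq C'\}$ is at finite Hausdorff distance from $Z$.
So it is also coarsely connected.
\end{proof}

\section{Tubes}
\label{Sec:Tubes}

From now on $\Phi$ is a pseudo-Anosov flow, without perfect fits, on $N = \Gamma \backslash \HH$.
It is transitive~\cite{Mosher92} and so has a Birkhoff section~\cite{Fried83, Brunella95}.
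Let $\Sigma$ be the union of the singular orbits and the boundary of the section.
So, up to reparametrisation, the flow on $N - \Sigma$ is the suspension of a pseudo-Anosov map whose singularities are all at punctures.
Give the fibres their flat metrics.
Normalise the suspension so that, in time $s$, it scales the unstable direction by $e^s$ and the stable direction by $e^{-s}$.

Fix a compact invariant set $K \subset N - \Sigma$.
Choose $\epsilon > 0$ so that the flat squares of side $4\epsilon$, centred on points of $K$, embed in their fibres and lie in a compact subset of $N - \Sigma$.
Reparametrise $\Phi$ to agree with the suspension on this subset.
Fix a height $h$ on $N$ climbing along $\Phi$, as provided by Lemma~\ref{Lem:BaseHeight}.
It is also a height on every finite cover of $N$.

We call a constant \emph{universal} if it depends only on these choices.
We write $O(1)$ for a quantity bounded by a universal constant.

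Suppose that $\gamma \subset \HH$ is an orbit lying over $K$.
The flat squares centred on $\gamma$ give a chart
\[
[-\epsilon, \epsilon]^2 \times \RR \to \HH
\]
with coordinates $(x,y,t)$.
In this chart $\gamma$ is the $t$--axis and $\Phi$ is given by $\dot x = x$, $\dot y = -y$, and $\dot t = 1$.
The chart is unique up to translating $t$ and changing the signs of $x$ and $y$.
Its image is the \emph{tube} $U(\gamma)$.
By compactness, $U(\gamma)$ contains a neighbourhood of $\gamma$ of universal radius.
Also, the distance between $(x,y,t)$ and $(0,0,t)$ is $O(1)$.

\begin{lemma}
\label{Lem:NoReturn}
The chart is injective.
Every orbit of $\Phi$ meets $U(\gamma)$ in a connected set.
\end{lemma}

\begin{proof}
The orbit segments in the domain are indexed by $(X, Y) = (x e^{-t}, y e^{t})$.
In the orbit space, $X$ injectively parametrises the unstable leaf of $\gamma$.
The stable leaf through $(X,Y)$ meets this leaf at $(X, 0)$, and so nowhere else.
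Thus the image of $(X,Y)$ in the orbit space determines $X$.
Similarly it determines $Y$.
So distinct segments map to distinct orbits; each segment maps injectively because orbits are embedded lines.
\end{proof}

\begin{lemma}
\label{Lem:Shadow}
For every $r$ there is a time $T(r)$ as follows.
Suppose that $\gamma$ lies over $K$.
Then every orbit segment of $\Phi$, of duration $T(r)$, that stays within distance $r$ of $\gamma$ meets the interior of $U(\gamma)$.
\end{lemma}

\begin{proof}
If not, take counterexamples $\gamma_n$ and $\alpha_n$, with the duration of $\alpha_n$ tending to infinity.
Translate by $\Gamma$ and pass to a subsequence so that the midpoints of the $\alpha_n$, and the closest points on the $\gamma_n$, converge.
The two limiting orbits are at bounded distance, so are equal by Theorem~\ref{Thm:Fenley}.
Thus the midpoint of $\alpha_n$ is eventually in the interior of $U(\gamma_n)$, a contradiction.
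\end{proof}

\section{Reversal}
\label{Sec:Reversal}

Suppose that $M = \Lambda \backslash \HH$ is a finite cover of $N$.
Suppose that $L \subset M$ is an $R$--sparse link of closed orbits lying over $K$, with an arbitrary orientation.
We call a component of its preimage in $\HH$ a \emph{strand}.
A strand, and its tube, is \emph{reversed} if its orientation disagrees with $\Phi$.
The notations $\gamma^\pm$ and $\gamma^*$ always refer to the orientation given by $\Phi$.
We will increase the universal constant $R$ finitely many times.
To begin, we take it large enough that the tubes about the strands are far apart.

\subsection{The reversed flow}

Fix a Lipschitz function $\sigma \colon [0, \epsilon] \to [-1,1]$ which equals $-1$ on $[0, \epsilon/2]$ and equals $1$ on $[3\epsilon/4, \epsilon]$.

\begin{definition}
The \emph{reversed flow} $\Theta$ agrees with $\Phi$ outside of the reversed tubes.
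Inside a reversed tube it is given by
\[
\dot x = x, \qquad \dot y = -y, \qquad \dot t = \sigma\big(\max(|x|, |y|)\big).
\]
\end{definition}

This is $\Lambda$--invariant, so gives a flow on $M$.
Each strand, with its chosen orientation, is an orbit of $\Theta$.
We make three observations.
\begin{enumerate}
\item
\label{Itm:Once}
The flows $\Theta$ and $\Phi$ enter and leave a tube through the same points.
So, by Lemma~\ref{Lem:NoReturn}, an orbit of $\Theta$ cannot return to a tube without first visiting a different reversed tube.
\item
\label{Itm:Speed}
We have $d(p, \Theta^s p) \leq A(s + 1)$ for a universal constant $A$.
\item
\label{Itm:Back}
In one passage through a tube, an orbit has $\max(|x|,|y|) \geq \epsilon/2$ for time at most $2 \log 2$.
So along a segment of duration $s$, in a reversed tube, $t$ decreases by an amount between $s - 3$ and $s$.
\end{enumerate}

\subsection{Climbing}

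\begin{proposition}
\label{Prop:Climb}
If $R$ is large then there is a height $h_L$ on $M$, with universal defect, which climbs along $\Theta$ with universal constants.
In particular, the orbits of $\Theta$ are quasigeodesics with universal constants.
\end{proposition}

\begin{proof}
For a reversed strand $\gamma$, let $\tau_\gamma \colon \HH \to \RR$ be closest point projection to $\gamma^*$, followed by signed arclength.
Fix a smooth function $\chi$ which equals one near zero and vanishes on $[1, \infty)$.
Summing over the reversed strands, define the one-form
\[
\beta = \sum_\gamma \chi\big(d(\cdot, \gamma^*)\big) \, d\tau_\gamma.
\]
The summands have disjoint supports.
As a function on $T^1 M$ the form $\beta$ is odd, with universal supremum and Lipschitz constant.
So $h_\beta$ has universal defect.
Let $c > 0$ be the rate at which $h$ climbs along $\Phi$.

Suppose that $\alpha$ is a segment of $\Theta$, from $p$ to $q$ and of duration $s$, inside a reversed tube $U(\gamma)$.
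By~\eqref{Itm:Back} the points $p$ and $q$ are within distance $O(1)$ of points of $\gamma$ which are time $s$ apart, with the later one near $p$.
Recall that $\gamma$ is a quasigeodesic and that $\beta$ restricts to arclength on $\gamma^*$.
So there are universal $c_1, c_2 > 0$ with
\[
h(p,q) \geq -c_1 s - O(1) \quad \mbox{and} \quad h_\beta(p,q) \leq -c_2 s + O(1).
\]
Set $\kappa = (c + c_1)/c_2$ and define $h_L = h - \kappa h_\beta$.
This has universal defect, say $D$, and
\begin{equation}
\label{Eqn:Climb}
h_L(p,q) \geq cs - O(1).
\end{equation}

Now fix a time $T$, to be chosen below.
Take $R$ so large that a segment of $\Theta$ of duration $T$, together with the geodesics joining its points, meets the tube or the support of the summand for at most one strand.

Suppose that $\alpha$ is a segment of $\Theta$, from $p$ to $q$ and of duration $s \leq T$, missing the interiors of the reversed tubes.
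So $\alpha$ is a segment of $\Phi$, and $h(p,q) \geq cs - O(1)$.
The geodesic $[p,q]$ meets the one-neighbourhood of $\gamma^*$ for at most one reversed strand $\gamma$, and does so in an interval $I$.
The part of $\alpha$ that fellow travels $I$ stays within a universal distance $r$ of $\gamma$.
By Lemma~\ref{Lem:Shadow} this part has duration at most $T(r)$.
So $I$ has length $O(1)$, and $|h_\beta(p,q)| = O(1)$.
Thus \eqref{Eqn:Climb} holds again, with an error independent of $T$.

By~\eqref{Itm:Once}, every segment of $\Theta$ of duration $T$ is a union of at most three segments of these two kinds.
So $h_L(p, \Theta^T p) \geq cT - O(1)$, with an error independent of $T$.
Choose $T$ so that the right-hand side is at least $D + 1$.
By induction $h_L(p, \Theta^{nT} p) \geq n$ for all $n \geq 1$.
With~\eqref{Itm:Speed}, this proves the proposition.
\end{proof}

\subsection{Fences}

Suppose that $\gamma$ is a strand, reversed or not.
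For $t \in \RR$, let $j_\pm(t) \in \partial \HH$ be the backward endpoint of the orbit of $\Theta$ through $(0, \pm \epsilon, t)$.
The \emph{fence} of $\gamma$ is
\[
J(\gamma) = j_+(\RR) \cup j_-(\RR) \cup \{\gamma^+, \gamma^-\}.
\]

\begin{proposition}
\label{Prop:Fence}
If $R$ is large then every fence is a closed curve that separates $\partial \HH$.
\end{proposition}

\begin{proof}
Let $r$ be large in comparison to the universal quasigeodesic constants of $\Theta$.
Consider the backward ray of $\Theta$ from $(0, \pm\epsilon, t)$.
If $R$ is large then, for time $T(r)$, this is a segment of $\Phi$ missing the interior of $U(\gamma)$.
By Lemma~\ref{Lem:Shadow} it leaves the $r$--neighbourhood of $\gamma$ within that time.
We deduce the following.
\begin{itemize}
\item[($*$)]
The projection of $j_\pm(t)$ to $\gamma^*$ is at distance $O(1)$ from $(0,0,t)$.
\end{itemize}
So both $j_+$ and $j_-$ extend continuously to $[-\infty, \infty]$, running from $\gamma^-$ to $\gamma^+$.
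Thus $J(\gamma)$ is a parametrised closed curve.

For any orbit $\gamma$ lying over $K$ we define $J^\Phi(\gamma)$ in the same way, using $\Phi$ in place of $\Theta$.
Again ($*$) holds.
By Lemma~\ref{Lem:NoReturn} the points $(0, \pm\epsilon, t)$ lie on pairwise distinct orbits of $\Phi$.
These are distinct from $\gamma$ and have forward endpoint $\gamma^+$.
By Theorem~\ref{Thm:Fenley} their backward endpoints are distinct from each other and from $\gamma^\pm$.
So $J^\Phi(\gamma)$ is a Jordan curve.

Suppose, for a contradiction, that there are covers, links, and strands $\gamma_n$, with $R_n$ tending to infinity, so that $J(\gamma_n)$ does not separate.
Translate by $\Gamma$ and pass to a subsequence so that the charts for $\gamma_n$ converge to a chart for an orbit $\gamma$ lying over $K$.
The backward rays defining $J(\gamma_n)$ are quasigeodesics with universal constants.
They agree with rays of $\Phi$ for times tending to infinity.
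So the parametrisation of $J(\gamma_n)$ converges to that of $J^\Phi(\gamma)$, uniformly for $t$ in any compact interval.
By ($*$) the convergence is uniform on all of $[-\infty, \infty]$.

Choose points $\xi$ and $\eta$ on opposite sides of $J^\Phi(\gamma)$.
For large $n$ the curve $J(\gamma_n)$ is homotopic to $J^\Phi(\gamma)$ in the annulus $\partial \HH - \{\xi, \eta\}$.
So it is essential there, and it separates $\xi$ from $\eta$.
This is the desired contradiction.
\end{proof}

\subsection{Tightening}

We now prove the main result, with an addendum that lets us tell the resulting flows apart.

\begin{theorem}
\label{Thm:Reversal}
With $\Phi$, $N$, $\Sigma$, and $K$ as in Section~\ref{Sec:Tubes}, there is a constant $R$ as follows.
Suppose that $M$ is a finite cover of $N$.
Suppose that $L \subset M$ is an $R$--sparse link of closed orbits lying over $K$, with an arbitrary orientation.
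Then $M$ carries a pseudo-Anosov flow $\Psi$, without perfect fits, so that every oriented component of $L$ is freely homotopic to a closed orbit of $\Psi$.

Furthermore, suppose that $\Delta$ is a finite set of closed orbits of $\Phi$ in $M$, each having a point at distance at least $R$ from $L$.
Then we may arrange that no orbit in $\Delta$, when reversed, is freely homotopic to a closed orbit of $\Psi$.
\end{theorem}

\begin{proof}
We first adjust the height $h_L$.
Suppose that $\delta \subset \HH$ is a lift of an orbit in $\Delta$.
We claim that no orbit of $\Theta$ runs from $\delta^+$ to $\delta^-$.
Such an orbit would be within Hausdorff distance $O(1)$ of $\delta$.
So it would pass near a point at distance $R$ from all strands.
There it would contain a segment of $\Phi$, of duration tending to infinity with $R$, fellow travelling $\delta$ backwards.
As $h$ climbs along both this segment and $\delta$, this is impossible for large $R$.
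This proves the claim.

Let $\calG_\Delta \subset T^1 M$ be the set of unit tangent vectors to the oriented closed geodesics homotopic to orbits in $\Delta$.
By the claim and by Theorem~\ref{Thm:Fenley}, the compact set $-(\calG(\Theta) \cup \calG_\Delta)$ is disjoint from $\calG_\Delta$.
Let $f$ be the distance to the former, and set $F(v) = f(v) - f(-v)$.
So $F \geq 0$ on $\calG(\Theta)$ and $F > 0$ on $\calG_\Delta$.
Thus $h' = h_L + \lambda h_F$ climbs along $\Theta$ for every $\lambda \geq 0$.
Choose $\lambda$ so large that $h'(z_0, \cdot)$ tends to $-\infty$ along rays to $\delta^-$, for all $\delta$ as above.

By Lemma~\ref{Lem:Uniform} we may apply Theorem~\ref{Thm:Tighten} to $h'$.
Let $\Psi$ be the resulting flow and let $P \subset \partial \HH$ be its set of forward endpoints.
So $h'(z_0, \cdot)$ tends to $+\infty$ along rays to points of $P$.
In particular no $\delta^-$ lies in $P$.
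This gives the addendum.

Suppose that $\gamma$ is a strand.
Let $\xi$ be its forward endpoint as an orbit of $\Theta$.
The set $P$ is a continuous image of $\HH$, so is connected.
It is $\Lambda$--invariant, so is dense.
By Proposition~\ref{Prop:Fence} it meets $J(\gamma)$.
However, every point of $J(\gamma) - \{\xi\}$ is a backward endpoint of $\Theta$.
Along rays to such points $h'(z_0, \cdot)$ tends to $-\infty$, so they do not lie in $P$.
We deduce that $\xi \in P$.

Let $g$ be the generator of the stabiliser of $\gamma$ in $\Lambda$ having $\xi$ as its attracting fixed point.
Take an orbit of $\Psi$ with forward endpoint $\xi$.
Its images under $g^{-n}$ subconverge to an orbit $\gamma'$ of $\Psi$, with forward endpoint $\xi$ and with the same pair of endpoints as $\gamma$.
Applying Theorem~\ref{Thm:Fenley} to both $\Phi$ and $\Psi$, we find that $\gamma$ and $\gamma'$ have the same stabiliser.
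So $\gamma'$ covers a closed orbit of $\Psi$ representing $g$.
\end{proof}

\section{Sparse graphs}
\label{Sec:Sparse}

To apply Theorem~\ref{Thm:Reversal} we need many sparse links.
We find them inside of a horseshoe.

\begin{lemma}
\label{Lem:Horseshoe}
There are elements $a, b \in \Gamma$ freely generating a free group, a compact invariant set $K \subset N - \Sigma$, and a constant $C_0$, as follows.
Suppose that $(g_i)$ is a bi-infinite sequence in $\Gamma$ with $g_i^{-1} g_{i+1} \in \{a, b\}$ for all $i$.
Then there is a unique orbit of $\Phi$ within Hausdorff distance $C_0$ of $\{g_i z_0\}$.
It lies over $K$.
\end{lemma}

\begin{proof}
The monodromy of $N - \Sigma$ has a periodic point with a transverse homoclinic point.
By the Birkhoff--Smale theorem, there is a rectangle in a fibre having two disjoint strips that a power of the monodromy maps across it.
Let $K$ be the suspension of the resulting horseshoe.
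Fix a lift $Q \subset \HH$ of the rectangle.
The flow carries its strips to $a_0 Q$ and $b_0 Q$, for some $a_0, b_0 \in \Gamma$.
Every itinerary is realised by an orbit over $K$, which meets the corresponding translates of $Q$ at bounded time intervals.
The two constant itineraries give distinct orbits.
By Theorem~\ref{Thm:Fenley} the axes of $a_0$ and $b_0$ are distinct.
So we may take $a$ and $b$ to be high powers of $a_0$ and $b_0$.
Uniqueness also follows from Theorem~\ref{Thm:Fenley}.
\end{proof}

Fix a finite symmetric set $B \subset \Gamma$ containing the identity.
Suppose that $\ell$ is even and that $V$ is a set with a right action of $\Gamma$.

\begin{definition}
An \emph{arc} in $V$ is a pair $e = (v, w)$ where $v \in V$ and $w$ is a positive word of length $\ell$ in $a$ and $b$.
Its \emph{ends} are its \emph{tail} $v$ and its \emph{head} $vw$.
Its \emph{points} are the elements $vu$, as $u$ ranges over the prefixes of $w$.
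Two arcs are \emph{close} if they have points $x$ and $x'$ with $x' \in xB$.

A \emph{theta graph} is a union of three directed paths of arcs $P_0$, $P_1$, and $P_2$.
Here $P_1$ and $P_2$ are distinct and non-trivial, and run from the last vertex of $P_0$ to the first.
The paths are embedded, and have no vertices in common, except as this requires.
We allow $P_0$ to be a single vertex.
\end{definition}

We say that $V$ is \emph{$\ell$--free} if no non-trivial element of $\Gamma$, which is a product of at most $10\ell$ elements of $B \cup \{a^{\pm 1}, b^{\pm 1}\}$, fixes a point of $V$.

\begin{proposition}
\label{Prop:Theta}
For every $B$ there is an $\ell$ as follows.
Suppose that $V$ is finite, non-empty, and $\ell$--free.
Then $V$ contains a theta graph in which any two close arcs share an end.
\end{proposition}

\begin{proof}
Set $k = 2^\ell$.
We write $\lesssim$ for an inequality that holds up to a factor polynomial in $\ell$, where the polynomial depends only on $B$.

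The \emph{zone} $Y(e)$ of an arc $e = (v,w)$ is the set of elements $vug$, where $g \in B$ and where $u$ is either
\begin{itemize}
\item a prefix of $w$ of length at least $\ell/2$, or
\item a positive word of length at most $3\ell/2$ that begins with $w$.
\end{itemize}
So $|Y(e)| \lesssim k^{1/2}$.
We need three counts.
\begin{enumerate}
\item[(a)]
Each element of $V$ is an end of at most $2k$ arcs.
There is at most one arc with a given tail and head, and the two ends of an arc are distinct.
\item[(b)]
Each element of $V$ is a point of at most $(\ell + 1)k$ arcs.
So the number of arcs having a point in $Y(e)$ is $\lesssim k^{3/2}$.
\item[(c)]
Given $v$ and $y$, the number of arcs $e$ with tail $v$ and with $y \in Y(e)$ is $\lesssim k^{1/2}$.
To see this, fix $g$ and the length of $u$.
As $V$ is $\ell$--free, the equation $vug = y$ determines $u$.
So it determines the first half of $w$.
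\end{enumerate}

Choose $S \subset V$ by including each element independently with probability $p = k^{-7/8}$.
An arc is \emph{active} if both of its ends lie in $S$.
An active arc $f$ \emph{spoils} an active arc $e$ if $f$ has a point in $Y(e)$ and the head of $e$ is not an end of $f$.
We call $v \in V$ \emph{bad} if either
\begin{itemize}
\item fewer than $302$ arcs with tail $v$ have their head in $S$, or
\item at least $300$ active arcs with tail $v$ are spoiled.
\end{itemize}
The number of arcs with tail $v$ and head in $S$ is binomial with mean $k^{1/8}$.
So, for large $\ell$, the first possibility has probability at most $\exp(-k^{1/8}/8)$.

Suppose that the second possibility occurs.
Then we can choose pairs $(e_i, f_i)$, for $1 \leq i \leq 100$, as follows.
The arc $e_i$ has tail $v$ and is spoiled by $f_i$.
Also, the head of $e_i$ is not in $E_i$, the set consisting of $v$ and the ends of all earlier arcs.
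This is possible because each pair adds at most three elements to $E_i$.

We bound the expected number of such sequences, one pair at a time.
Suppose that $n$ of the ends of $f_i$ lie outside of $E_i$.
With the head of $e_i$, these give $n + 1$ new elements that must lie in $S$.
By (a), (b), and (c), the number of choices of $(e_i, f_i)$, multiplied by $p^{n+1}$, is
\[
\begin{array}{ll}
\lesssim k \cdot k^{3/2} \cdot p^3 = k^{-1/8} & \mbox{if $n = 2$,} \\[2pt]
\lesssim k \cdot k^{1/2} \cdot p^2 = k^{-1/4} & \mbox{if $n = 1$, and} \\[2pt]
\lesssim 1 \cdot k^{1/2} \cdot p = k^{-3/8} & \mbox{if $n = 0$.}
\end{array}
\]
Here we choose $e_i$ first when $n = 2$, and $f_i$ first otherwise.
Thus $v$ is bad with probability $\lesssim k^{-100/8}$.

Whether $v$ is bad depends only on $S \cap vX$, for a fixed set $X \subset \Gamma$ with $|X| \lesssim k^{5/2}$.
So this event is mutually independent of all but $\lesssim k^5$ of the others.
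For large $\ell$ the Lov\'asz local lemma~\cite[Chapter~5]{AlonSpencer} provides a set $S$ with no bad elements.

This $S$ is non-empty, and each of its elements is the tail of at least two unspoiled active arcs.
In the directed graph formed by these arcs, choose a strongly connected component that no arc leaves.
Choose a cycle in the component and a further arc with tail on the cycle.
Continue this arc by a shortest path back to the cycle.
The result is a theta graph $H$.

Finally, suppose that $e$ and $f$ are close arcs of $H$.
So $f$ has a point in $vuB$, where $v$ is the tail of $e$ and $vu$ is a point of $e$.
If $u$ has length at least $\ell/2$ then $f$ meets $Y(e)$.
As $e$ is unspoiled, its head is an end of $f$.
Otherwise, let $e'$ be an arc of $H$ with head $v$.
Then $f$ meets $Y(e')$.
As $e'$ is unspoiled, $v$ is an end of $f$.
\end{proof}

\section{Counting}
\label{Sec:Counting}

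\begin{theorem}
\label{Thm:Growth}
Suppose that the closed hyperbolic three-manifold $N$ carries a pseudo-Anosov flow without perfect fits.
Then there is a constant $R_0$ as follows.
Suppose that $M$ is a finite cover of $N$ with injectivity radius at least $R_0$.
Then every degree $d$ cover of $M$ carries at least $(4/3)^d$ pairwise inequivalent pseudo-Anosov flows without perfect fits.
\end{theorem}

\begin{proof}
Take $a$, $b$, $K$, and $C_0$ from Lemma~\ref{Lem:Horseshoe}.
Take $R$ from Theorem~\ref{Thm:Reversal}.
Set
\[
B = \{g \in \Gamma : d(z_0, g z_0) \leq R + 2C_0\}
\]
and take $\ell$ from Proposition~\ref{Prop:Theta}.
Write $M = \Lambda \backslash \HH$ and set $V = \Lambda \backslash \Gamma$.
An element of $\Gamma$ fixes a point of $V$ exactly when it is conjugate into $\Lambda$.
So $V$ is $\ell$--free once $R_0$ is large.
Let $H$ be the resulting theta graph and let $\widetilde H$ be its preimage, a graph of arcs in $\Gamma$.
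Suppose that two arcs of $\widetilde H$ are close.
Then their images in $V$ share an end.
As $V$ is $\ell$--free, the arcs themselves share an end.

Suppose that $M' = \Lambda' \backslash \HH$ covers $M$ with degree $d$.
Then $H' = \Lambda' \backslash \widetilde H$ covers $H$ with degree $d$.
A \emph{multi-cycle} $Z$ is a possibly empty union of vertex-disjoint directed cycles in $H'$.
Its preimage $\widetilde Z$ is a union of disjoint bi-infinite paths.
By Lemma~\ref{Lem:Horseshoe} each of these determines an orbit lying over $K$.
Arcs on distinct paths share no end, so are not close.
Thus the orbits are at distance at least $R$ from each other, and they cover an $R$--sparse link $L_Z \subset M'$.

There are finitely many multi-cycles.
Let $\Delta_Z$ consist of the components, of all of the links $L_{Z'}$, that have a point at distance at least $R$ from $L_Z$.
Apply Theorem~\ref{Thm:Reversal} to $\Delta_Z$ and $L_Z$, reversing every component.
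This gives a flow $\Psi_Z$.

We claim that distinct multi-cycles $Z$ and $Z'$ give inequivalent flows.
By (a), one of $P_1$ and $P_2$ has an interior vertex.
It follows that a multi-cycle is determined by its set of vertices.
So we may suppose that $z \in \Gamma$ is a vertex of $\widetilde Z$ but not of $\widetilde Z'$.
Let $e$ and $e'$ be the arcs of $\widetilde Z$ entering and leaving $z$.
Suppose that an arc $f$ of $\widetilde Z'$ has a point in $zB$.
Then $f$ shares an end with $e$ and shares an end with $e'$; neither is $z$.
So the ends of $f$ differ by a positive word of length $2\ell$.
This is impossible, as $a$ and $b$ are free generators.
Thus the component $\delta$ of $L_Z$ corresponding to $z$ lies in $\Delta_{Z'}$.
The reverse of $\delta$ is freely homotopic to a closed orbit of $\Psi_Z$, but not to one of $\Psi_{Z'}$.
This proves the claim.

It remains to count multi-cycles.
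Form a bipartite multigraph having a left and a right vertex for each of the $d$ lifts of $P_0$ to $H'$.
For each lift of $P_1$ or $P_2$, join the left vertex of the lift of $P_0$ that it leaves to the right vertex of the lift that it enters.
Also, join the two vertices belonging to each lift of $P_0$.
This multigraph is three-regular.
Its perfect matchings are in bijection with the multi-cycles; the edges of the last kind record the unused lifts of $P_0$.
By the theorem of Voorhoeve~\cite{Voorhoeve79} (see also~\cite{Schrijver98}), a three-regular bipartite multigraph with $2d$ vertices has at least $(4/3)^d$ perfect matchings.
\end{proof}

\begin{corollary}
\label{Cor:Towers}
Every closed hyperbolic three-manifold has a finite cover $M$ satisfying the conclusion of Theorem~\ref{Thm:Growth}.
If $N$ is as in that theorem then, in every tower of covers of $N$ with injectivity radii tending to infinity, the number of flows grows at least exponentially with the volume.
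\end{corollary}

\begin{proof}
By Agol's theorem~\cite{Agol13} some finite cover fibres over the circle.
Its suspension flow is pseudo-Anosov without perfect fits.
By residual finiteness it has covers of arbitrarily large injectivity radius.
For the second statement, take $M$ to be the first term of the tower with injectivity radius at least $R_0$.
\end{proof}

\begin{remark}
The growth remains exponential if we allow orbit equivalences that are not homotopic to the identity.
By Mostow rigidity, this divides the count by at most the order of the isometry group.
That order is at most linear in the volume.
\end{remark}

\begin{corollary}
\label{Cor:Cyclic}
Every pseudo-Anosov map of a closed surface has a power with a lift $f$, to a finite cover, as follows.
For all $d$, the mapping torus $M_d$ of $f^d$ carries at least $(4/3)^d$ pairwise inequivalent pseudo-Anosov flows without perfect fits.
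For infinitely many $d$, the number of pseudo-Anosov suspension flows on $M_d$ is the same as on $M_1$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{Thm:Growth} to the original mapping torus, and let $f$ be the monodromy of the cover $M$.
Suppose that $d$ is coprime to the orders of all roots of unity that are eigenvalues of $f$ on first cohomology.
Then pulling back is an isomorphism from $H^1(M_1; \RR)$ to $H^1(M_d; \RR)$, and it identifies the fibred cones.
By Fried~\cite{Fried79} the pseudo-Anosov suspension flows correspond bijectively to these cones.
\end{proof}

\subsection{Final questions}
\label{Sec:Questions}

By Lemma~\ref{Lem:Uniform}, to find a pseudo-Anosov flow it is enough to find a height that climbs along some flow.
This is a local condition, and we have used a large injectivity radius to modify one solution.
We do not know how to produce a solution from nothing.

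\begin{question}
Does every closed hyperbolic three-manifold with sufficiently large injectivity radius carry a pseudo-Anosov flow without perfect fits?
\end{question}

Our proof finds some of the closed orbits of the tightened flow $\Psi$, but it does not find the singular ones.

\begin{question}
How are the veering triangulation and the dynamic pair for $\Psi$ obtained from those for $\Phi$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Agol08}
I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem{Agol11}
I.~Agol, \emph{Ideal triangulations of pseudo-Anosov mapping tori}, Contemp. Math. \textbf{560} (2011), 1--17.

\bibitem{Agol13}
I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves, and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{AlonSpencer}
N.~Alon and J.~Spencer, \emph{The probabilistic method}, fourth edition, Wiley, 2016.

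\bibitem{BargeGhys88}
J.~Barge and \'E.~Ghys, \emph{Surfaces et cohomologie born\'ee}, Invent. Math. \textbf{92} (1988), 509--526.

\bibitem{BTZ26}
T.~Barthelm\'e, C.~C.~Tsang, and J.~Zung, \emph{Finiteness of veering triangulations}, arXiv:2607.10398.

\bibitem{BBY17}
F.~B\'eguin, C.~Bonatti, and B.~Yu, \emph{Building Anosov flows on 3-manifolds}, Geom. Topol. \textbf{21} (2017), 1837--1930.

\bibitem{BowdenMann22}
J.~Bowden and K.~Mann, \emph{$C^0$ stability of boundary actions and inequivalent Anosov flows}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022), 1003--1046.

\bibitem{Brooks81}
R.~Brooks, \emph{Some remarks on bounded cohomology}, Ann. of Math. Stud. \textbf{97} (1981), 53--63.

\bibitem{Brunella95}
M.~Brunella, \emph{Surfaces of section for expansive flows on three-manifolds}, J. Math. Soc. Japan \textbf{47} (1995), 491--501.

\bibitem{CL24}
D.~Calegari and I.~Loukidou, \emph{Zippers}, arXiv:2411.15610.

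\bibitem{CL26}
D.~Calegari and I.~Loukidou, \emph{CaTherine wheels}, arXiv:2604.24619.

\bibitem{DR10}
N.~Dunfield and D.~Ramakrishnan, \emph{Increasing the number of fibered faces of arithmetic hyperbolic 3-manifolds}, Amer. J. Math. \textbf{132} (2010), 53--97.

\bibitem{Fenley12}
S.~Fenley, \emph{Ideal boundaries of pseudo-Anosov flows and uniform convergence groups with connections and applications to large scale geometry}, Geom. Topol. \textbf{16} (2012), 1--110.

\bibitem{FrankelLandry}
S.~Frankel and M.~Landry, \emph{From quasigeodesic to pseudo-Anosov flows}, preprint, 2025.

\bibitem{Fried79}
D.~Fried, \emph{Fibrations over $S^1$ with pseudo-Anosov monodromy}, Ast\'erisque \textbf{66--67} (1979), 251--266.

\bibitem{Fried83}
D.~Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology \textbf{22} (1983), 299--303.

\bibitem{Gabai83}
D.~Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. \textbf{18} (1983), 445--503.

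\bibitem{GabaiLi26}
D.~Gabai and L.~Q.~Li, \emph{Finiteness of Anosov and pseudo-Anosov flows on hyperbolic 3-manifolds}, arXiv:2610.24190.

\bibitem{LMT23}
M.~Landry, Y.~Minsky, and S.~Taylor, \emph{Flows, growth rates, and the veering polynomial}, Ergodic Theory Dynam. Systems \textbf{43} (2023), 3026--3107.

\bibitem{Mosher92}
L.~Mosher, \emph{Dynamical systems and the homology norm of a 3-manifold, I: efficient intersection of surfaces and flows}, Duke Math. J. \textbf{65} (1992), 449--500.

\bibitem{Mosher96}
L.~Mosher, \emph{Laminations and flows transverse to finite depth foliations}, preprint, 1996.

\bibitem{Parlak}
A.~Parlak, \emph{Mutations and faces of the Thurston norm ball dynamically represented by multiple distinct flows}, preprint, 2023.

\bibitem{SS23}
S.~Schleimer and H.~Segerman, \emph{From veering triangulations to dynamic pairs}, arXiv:2305.08799.

\bibitem{Schrijver98}
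A.~Schrijver, \emph{Counting 1-factors in regular bipartite graphs}, J. Combin. Theory Ser. B \textbf{72} (1998), 122--135.

\bibitem{Voorhoeve79}
M.~Voorhoeve, \emph{A lower bound for the permanents of certain $(0,1)$-matrices}, Indag. Math. \textbf{41} (1979), 83--86.

\end{thebibliography}

\end{document}
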